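# The exact arithmetic condition in the multidimensional Siegel center problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Λ be a non-resonant diagonal unitary matrix. We prove that all holomorphic germs of ℂⁿ with linear part Λ are linearizable if and only if Siegel's products of small divisors grow at most exponentially. For n ≥ 2 we assume that the eigenvalues have no multiplicative relations, either exact or accurate beyond every tower of exponentials. This extends the Brjuno–Yoccoz theorem to all dimensions. For n ≥ 2 the criterion is strictly weaker than Brjuno's condition. The main tool is a twisted conjugacy theorem whose counterterm extends to a larger domain than the perturbation.

## 1. Introduction

Let Λ = diag(λ₁,…,λₙ) with |λⱼ| = 1. We assume that λ is *non-resonant*: $\lambda^k\ne\lambda_j$ for all j and all $k\in\mathbb N^n$ with |k| ≥ 2. Integer vectors carry the ℓ¹ norm. We write f = O(2) if f(0) = 0 and Df(0) = 0.

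For each germ f = O(2) there is a unique formal series $h_f=\mathrm{id}+O(2)$ such that
$$h_f\circ\Lambda=(\Lambda+f)\circ h_f .$$
The center problem asks for which λ all the series $h_f$ converge. Put
$$\varepsilon_k=\min\big(1,\min_j|\lambda^k-\lambda_j|\big),\qquad \omega(m)=\min_{2\le|k|\le m}\varepsilon_k .$$

### Previous results

Improving on Siegel [S], Brjuno [B] proved convergence in every dimension under the condition
$$\sum_\nu 2^{-\nu}\log\frac1{\omega(2^{\nu+1})}<\infty. \tag{B}$$
Yoccoz [Y] proved that (B) is necessary when n = 1.

For n ≥ 2 the exact condition has remained open; see [A] for a survey. To my knowledge, the only general necessary conditions were Cremer's, $\log(1/\varepsilon_k)=O(|k|)$, and those inherited from dimension one.

For diffeomorphisms of tori, Argentieri and Corsi [AC] found a sufficient condition weaker than Brjuno's by using the directions of the near-resonances. They suggested that a similar statement holds for germs, and they prove no converse. The optimal condition on tori is described as largely open in [CLGMM].

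### New results

Define Siegel's numbers by
$$\delta_{e_i}=1,\qquad \delta_k=\varepsilon_k^{-1}\max\{\delta_{k'}\delta_{k''}:\ k'+k''=k,\ \ k',k''\in\mathbb N^n\setminus0\}.$$
They depend only on λ. The criterion is
$$\log\delta_k=O(|k|). \tag{S}$$
Write $\exp_m$ for the m-fold iterate of exp. Our side hypothesis is
$$\exists m_0\quad\forall v\in\mathbb Z^n\setminus 0:\qquad |\lambda^v-1|\ge 1/\exp_{m_0}(|v|). \tag{E}$$
Let $\mathbb D_r$ be the open polydisc of radius r, and let ℬ be the Banach space of bounded holomorphic maps f = O(2) on $\mathbb D_1$.

**Theorem A.** *Assume n = 1 or (E). The following are equivalent.*

1. *Condition (S) holds.*
2. *Every holomorphic germ with linear part Λ is holomorphically linearizable.*
3. *The set of f ∈ ℬ for which Λ + f is linearizable is not meagre.*

**Theorem B.** *For each n ≥ 2 there are λ and λ′ that satisfy (E), violate (B), and obey*
$$\log\omega_\lambda(m)-\log\omega_{\lambda'}(m)=O(\log^2m),$$
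*such that every germ with linear part Λ is linearizable, while a generic germ with linear part Λ′ is not.*

So Brjuno's condition is not necessary for n ≥ 2. Moreover, no condition on ω that is insensitive to such errors can be exact.

The implication 1⇒2 is classical and does not need (E). The new part of Theorem A is 3⇒1, whose proof does not use Yoccoz's theorem. If Cremer's condition fails, all three statements are false. The only non-resonant unitary case in which we leave the equivalence undecided is therefore the one where Cremer's condition holds and (E) fails. We do not treat eigenvalues off the unit circle.

### Method

We use the idea of Herman's twisted conjugacy, as presented by Féjoz [F] and going back to Moser [M]. One makes a conjugacy equation solvable by moving its obstruction into a counterterm.

In [F] the counterterm is a frequency shift. Here it is a map that is holomorphic on a larger domain. Each scale of near-resonances cuts a domain D down to a smaller domain D′, and every small perturbation of Λ on D′ turns out to be conjugate to a small perturbation on D. Uniform linearizability therefore passes from D to D′. Hence the successive cuts never exhaust the domain, and this implies (S).

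Enlarging the domain one scale at a time is in the spirit of [Y]. Rotating the resonant directions, as we do in Theorem B, is an idea of [AC].

## 2. Sufficiency and uniformity

The coefficients of $h=h_f$ satisfy
$$(\lambda^k-\lambda_j)h_{k,j}=[f_j\circ h]_k .$$
Suppose $|f_{m,j}|\le A^{|m|}$, and let $s=\sum s_kz^k$ be the convergent solution of $s=\sum z_i+\sum_{|m|\ge2}(As)^{|m|}$ with s(0) = 0. We have $\delta_{k^1}\cdots\delta_{k^\nu}\le\varepsilon_k\delta_k$ whenever $k=k^1+\dots+k^\nu$ and ν ≥ 2. Induction gives $|h_{k,j}|\le s_k\delta_k$. This is Siegel's proof of 1⇒2, and 2⇒3 is trivial.

A *polyhedron* is a set
$$D=\{z:|z^m|\le b_m\text{ for }m\in I\}\subset\overline{\mathbb D}_1,$$
with $I\subset\mathbb N^n\setminus0$ finite and all $b_m>0$. Its *complexity* is the maximum of #I and the lengths |m|, m ∈ I. Write $\|\cdot\|_D$ for the supremum norm on its interior, and put $M_D(k)=\max_D|z^k|$.

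Call D *(η,r)-good* if $\mathbb D_r\subset D$ and, for all f = O(2) with $\|f\|_D\le\eta$, the series $h_f$ converges on $\mathbb D_r$ with $|h_f-\mathrm{id}|\le1$. The Schwarz lemma applied to $s\mapsto h_{sf}$ then gives
$$|h_f-\mathrm{id}|\le\|f\|_D/\eta\quad\text{on }\mathbb D_r. \tag{2.1}$$

**Lemma 1.** *Under statement 3, the closed unit polydisc is (1,r₀)-good for some r₀ ∈ (0,1).*

*Proof.* We use polynomial dependence on f, as in [PM]. Each $h_{k,j}$ is a continuous polynomial on ℬ of degree at most |k|. One of the closed sets $\{f:|h_{k,j}(f)|\le A^{|k|}\ \forall k,j\}$, A ∈ ℕ, contains a ball. Bernstein's growth inequality on the complex lines through its center gives the same bounds on the unit ball of ℬ, with a larger A. ∎

Taking $f=z^ke_j$ gives $\varepsilon_k\ge r_0^{|k|}$, which is Cremer's condition. For n = 1 this implies (E). We may therefore assume (E) in proving 3⇒1.

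## 3. Reduction to sparse sequences of cuts

A *level* is a number t ∈ {1,2,4,…}. A vector $k\in\mathbb N^n\setminus0$ is *t-resonant* if
$$|k|\le t^2\quad\text{and}\quad 0<|\lambda^k-\mu|\le2e^{-t}\ \text{ for some }\mu\in\{1,\lambda_1,\dots,\lambda_n\}.$$

Let X be a finite set coloured with n colours. For B ⊂ X, let k(B) ∈ ℕⁿ count the colours in B. Given a set 𝒯 of levels, consider partitions $(\mathcal P_t)_{t\in\mathcal T}$ of X such that $\mathcal P_t$ refines $\mathcal P_{t'}$ when t < t′. A cell $B\in\mathcal P_t$ is *counted* if k(B) is t-resonant, and it then gains t. Let $\Gamma_{\mathcal T}(k)$ be the largest total gain when k(X) = k.

Clearly $\Gamma_{\mathcal T\cup\mathcal T'}\le\Gamma_{\mathcal T}+\Gamma_{\mathcal T'}$, and $\Gamma_{\mathcal T}(k)=O(|k|)$ if 𝒯 is finite.

A family of sets is *laminar* if any two members are nested or disjoint. The next lemma is a form of Siegel's counting argument.

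**Lemma 2.** *Let ℒ be a laminar family of nonempty subsets of X. Suppose that each B ∈ ℒ has a level t(B) ∈ 𝒯 with $0<|\lambda^{k(B)}-\mu_B|\le e^{-t(B)}$, where $\mu_B\in\{1,\lambda_1,\dots,\lambda_n\}$. Then*
$$\sum_B t(B)\le2(n+1)\big(\Gamma_{\mathcal T}(k(X))+2\,\#X\big).$$

*Proof.* Split ℒ into n + 1 families on which $\mu_B$ is constant, and treat each separately. Put $\mathcal L_t=\{B:t(B)\ge t\}$, and let $\mathcal P_t$ be the partition generated by $\mathcal L_t$. These partitions are nested as required.

In the inclusion forest of $\mathcal L_t$, at least half of the members have at most one child. A childless member B is a cell. If B has exactly one child B′, then B∖B′ is a cell, and
$$0<|\lambda^{k(B\setminus B')}-1|\le2e^{-t}.$$
All these cells are counted, except at most #X/t² that have more than t² elements. Now use $\sum_B t(B)\le\sum_{t\in\mathcal T} t\,\#\mathcal L_t$ and $\sum1/t\le2$. ∎

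Call a level t *active* if some v ∈ ℤⁿ satisfies |v| ≤ 5t² and $e^{-2t}<|\lambda^v-1|\le e^{-t}$.

**Lemma 3.** *We have $\log\delta_k=O(|k|+\Gamma_{\rm active}(k))$.*

*Proof.* Unfolding the recursion writes $\log\delta_k=\sum_B\log(1/\varepsilon_{k(B)})$ over a laminar family of |k| − 1 sets. Discard the terms below 1 and round the others down to levels. Lemma 2 gives $\log\delta_k=O(|k|+\Gamma_{\rm all}(k))$.

Now take partitions realizing $\Gamma_{\rm all}(k)$. Level 1 gains at most |k|. The sets counted at levels t ≥ 2 form a laminar family. For such a set B, let t(B) be the largest level with $0<|\lambda^{k(B)}-\mu|\le e^{-t(B)}$ for some μ.

Every level at which B is counted is at most 2t(B). So B gains at most 4t(B) in total, and #B ≤ 4t(B)². In particular t(B) is active. Apply Lemma 2 again. ∎

**Lemma 4.** *For any m and t₀, the active levels are the union of a finite set and finitely many sequences (finite or infinite) satisfying $t_1\ge t_0$ and $t_{i+1}\ge\exp_m(t_i)$.*

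*Proof.* Some iterate of $t\mapsto e^{\sqrt t}$ eventually dominates $\exp_m$. It therefore suffices to show that, for large t, the interval $[t,e^{\sqrt t}]$ contains at most 2n active levels.

Otherwise it contains active levels $s_0,\dots,s_n$ with $s_{i+1}\ge4s_i$. Let $v_i$ be the corresponding vectors and $a_i=\arg\lambda^{v_i}\in(-\pi,\pi]$. Cramer's rule gives a nontrivial integer relation $\sum c_iv_i=0$ with $|c_i|\le e^{O(\sqrt t)}$. The number $\sum c_ia_i$ lies in 2πℤ and is small, so it vanishes. But its first nonzero term has modulus at least $e^{-2s_i}$, while the later terms total at most $e^{O(\sqrt t)-4s_i}$. This is a contradiction. ∎

At level t, define n + 2 sets of vectors l ∈ ℕⁿ with 1 ≤ |l| ≤ t²:

- *type j* (1 ≤ j ≤ n): $l_j=0$ and $0<|\lambda^l-\lambda_j|\le2e^{-t}$;
- *type ±*: $|\lambda^l-1|\le2e^{-t}$ and $\pm\arg\lambda^l>0$.

Every t-resonant vector has the form l or $l+e_j$, with l in one of these sets. If ℛ is one of the sets, the corresponding *cut* of a polyhedron D is
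$$D'=\{z\in D:\ |z^l|\le e^{-t/4}M_D(l)\text{ for all }l\in\mathcal R\}.$$

**Lemma 5.** *Let 𝒯 = {t₁ < t₂ < …}. For each type, put $D_0=\overline{\mathbb D}_1$ and let $D_i$ be the cut of $D_{i-1}$ of that type at level $t_i$. If all these polyhedra contain a fixed $\mathbb D_r$, then $\Gamma_{\mathcal T}(k)=O(|k|)$.*

*Proof.* Fix a type, and count only the cells whose vector is l or $l+e_j$ with l of that type. Let $\gamma_i(k)$ be the largest gain from the levels $t_1,\dots,t_i$.

The functions $m_i=-\log M_{D_i}$ are nonnegative, superadditive and nondecreasing in i. They satisfy $m_i(k)\le|k|\log(1/r)$. We prove $\gamma_i\le8m_i$ by induction.

By superadditivity, it suffices to bound the gain inside one cell B of level $t_i$. If B is not counted, the induction hypothesis applies directly. Suppose B is counted, with vector l or $l+e_j$. Deleting one point changes at most one cell at each lower level, and $\sum_{i'<i}t_{i'}\le t_i$. So the gain inside B is at most
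$$\gamma_{i-1}(l)+2t_i\le8\big(m_{i-1}(l)+t_i/4\big)\le8m_i(l)\le8m_i(k(B)).\qquad∎$$

The analytic part of the proof is the following statement.

**Proposition 6.** *Assume (E) and fix $r_*\in(0,1)$. There are m ≥ 1 and t₀ with the following property. Let t ≥ t₀ be a level, and let D be a (1/t,r)-good polyhedron of complexity at most t, with $r\ge r_*$. Then every cut D′ at level t is $(1/\exp_m(t),\,r-t^{-1/2})$-good.*

*Proof of 3⇒1, assuming Proposition 6.* Take r₀ from Lemma 1 and put $r_*=r_0/2$. Apply Lemma 4 with m from Proposition 6, and with t₀ so large that $\sum t_i^{-1/2}\le r_0/2$ along each sequence.

Along such a sequence, induction shows that $D_i$ has complexity at most $\exp(t_i)\le t_{i+1}$ and is $\big(1/\exp_m(t_i),\ r_0-\sum_{i'\le i}t_{i'}^{-1/2}\big)$-good. In particular $D_i\supset\mathbb D_{r_*}$. Lemmas 5 and 3 give (S). ∎

Sections 4–6 prove Proposition 6.

**Convention.** In these sections t exceeds a threshold depending on λ and $r_*$. A number is *controlled* if it is at most $\exp_m(t)$ for some m depending only on n and m₀. The letter C denotes controlled numbers ≥ 1, which may change from line to line. Sums, products and exponentials of controlled numbers are controlled.

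We write |z| for the Euclidean norm, $z^+=(|z_1|,\dots,|z_n|)$, and $\mathbb R^n_+=[0,\infty)^n$.

## 4. A model for one cut

Let ℛ define the cut. We may assume that it is nonempty. For l ∈ ℛ put
$$u_l(z)=2e^{t/4}z^l/M_D(l),$$
so that $D'=D\cap\{|u_l|\le2\ \forall l\}$.

Apply the goodness of D to $f=e^{-t/2}z^ke_j/M_D(l)$. Here k = l in type j, where |l| ≥ 2 because t is large. In type ± take $k=l+e_1$ and j = 1. The $z^k$-coefficient of $h_f$ has modulus at least $e^{t/2}/(2M_D(l))$. By Cauchy's inequality it is at most $r^{-|l|-1}$. Hence
$$\sum_l|u_l|\le e^{-t/5}\quad\text{on }\mathbb D_r. \tag{4.1}$$
In particular $\mathbb D_r\subset D'$.

We now construct H = id + O(2), with nonnegative Taylor coefficients, and N = Λ + O(2) such that
$$N\circ H=H\circ\Lambda\ \text{ near }0,\qquad\|N-\Lambda\|_D\le e^{-2t/3},\qquad|H-\mathrm{id}|\le e^{-t/6}\text{ on }\mathbb D_r. \tag{4.2}$$

**Type j.** The $u_l$ do not depend on $z_j$. Take
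$$H(z)=z+\sum_l u_l(z)e_j,\qquad N(w)=\Lambda w+\sum_l(\lambda^l-\lambda_j)u_l(w)e_j.$$
Then H is a polynomial automorphism, and (4.2) is immediate.

**Type ±.** Put $a_l=\arg\lambda^l$ and q = t². In independent variables $(U_l)_{l\in\mathcal R}$, let $A=\sum a_lU_l\partial_l$. Define a formal series S by
$$AS=\sum_l a_lU_le^{|l|S},\qquad S(0)=0.$$
The $a_l$ have a common sign, so S exists, is unique, and has nonnegative coefficients. Put
$$\sigma(z)=S(u(z)),\qquad H(z)=e^{\sigma(z)}z.$$

To estimate S we may suppose that all $a_l>0$. Let ≪ denote coefficientwise domination, and put $B=\sum a_l|l|U_le^{|l|S}\ll qAS$. We have
$$(A+a_l)\partial_lS=a_le^{|l|S}+B\,\partial_lS,\qquad (A+a_l)e^{qS}=a_le^{qS}+q(AS)e^{qS}.$$
Induction on the degree gives $\partial_lS\ll e^{qS}$. The same domination holds for each Taylor truncation of S. Passing to the limit, and allowing the value S = ∞, we obtain:
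$$e^{-qS}\text{ is }q\text{-Lipschitz on }\mathbb R_+^{\mathcal R}\text{ for the }\ell^1\text{ norm}. \tag{4.3}$$
With (4.1), this gives the last bound in (4.2).

On the $U_l$-axis we have $S=-|l|^{-1}\log(1-|l|U_l)$. Therefore $\sigma(z^+)<\infty$ implies $|u_l(z)|<1$.

The series $J=1+\sum|l|U_l\partial_lS$ satisfies AJ = BJ. Thus
$$0\ll\log J\ll qS,\qquad\det DH=e^{n\sigma}J(u). \tag{4.4}$$

Return to the actual signs of the $a_l$. Suppose $\sigma(z^+)<\infty$ and put w = H(z). On the half-plane $\operatorname{Re}(sa_l)\le0$, the function $y(s)=S\big((e^{sa_l}u_l(z))_l\big)-\sigma(z)$ solves
$$y'=\sum_l a_le^{sa_l}u_l(w)e^{|l|y},\qquad y(0)=0. \tag{4.5}$$
This equation depends only on w, and y(s) → −σ(z) as $sa_l\to-\infty$. So w determines z. That is, H is injective on $\{\sigma(z^+)<\infty\}$.

For every w ∈ D we have $\sum|a_lu_l(w)|\le2\pi\,\#\mathcal R\,e^{-3t/4}$. Hence (4.5) can be solved along the segment [0,i], holomorphically in w, with |y| at most twice this bound. Put $N(w)=e^{y(i)}\Lambda w$. Since σ(Λz) = σ(z) + y(i), we obtain (4.2).

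**The domains.** In both cases, let c = 1/(8n) and define
$$P(w)=c\sum_i w_i+\frac1{4\,\#I}\sum_{m\in I}\Big(\frac{w^m}{b_m}\Big)^t,\qquad\rho(w)=\operatorname{Re}P(w)+c|w|^2,$$
$$Q=P\circ H+c\sum_iH_i^2,\qquad\Omega_s=\{z:Q(z^+)<s\}.$$
Then ρ ≤ 1/2 on D. The series Q has nonnegative coefficients, and its linear part is $c\sum z_i$.

**Lemma 7.** *Put $\vartheta=(12t)^{1/t}$. Then $\mathbb D_r\subset\Omega_{3/4}$ and $\Omega_3\subset\vartheta D'$. On a 1/C-neighbourhood of Ω₃, the series H converges absolutely, is injective, and satisfies $|H|+|DH^{-1}|\le C$.*

*Proof.* The first inclusion follows from (4.2), because deg P ≤ t² and ρ ≤ 1/2 on $\mathbb D_r$.

Let $x\in\Omega_3\cap\mathbb R^n_+$. Then x ≤ H(x) coordinatewise, and P(H(x)) < 3. So both x and H(x) lie in ϑD. Also $u_l(x)\le2$. This was shown above in type ±, and in type j it follows from $u_l(x)\le H_j(x)\le\vartheta$. Hence x ∈ ϑD′.

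The last assertion is clear in type j. In type ±, either $x\in\mathbb D_r$, or some $x_i\ge r_*$ and $e^{\sigma(x)}x_i\le2$. So σ(x) is bounded in terms of $r_*$. By (4.3), a bound persists on a 1/C-neighbourhood of Ω₃. Now use (4.4) and Cauchy's inequalities. ∎

After shrinking this neighbourhood, H and Q have controlled first and second derivatives on it. Consequently, for s < s′ ≤ 3, the set $\Omega_{s'}$ contains the (s′−s)/C-neighbourhood of $\Omega_s$. The same holds for their images under H.

## 5. The twisted conjugacy

**Theorem 8.** *Let f = O(2) be holomorphic on Ω₃, with $\epsilon=\sup|f|\le1/C$. Then there are v = O(2) holomorphic on $\Omega_{3/4}$ and g = O(2) holomorphic on the interior of D, both bounded by Cε, such that as germs at 0*
$$\Lambda+f=\Phi\circ(N+g)\circ\Phi^{-1},\qquad\Phi=(\mathrm{id}+v)\circ H^{-1}.$$

The proof uses small divisors only up to a controlled order. High-frequency terms concentrated near $\mathbb R^n_+$ are absorbed by the counterterm g. The other high-frequency terms are moved towards $\mathbb R^n_+$ by the rotation.

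### 5.1. Absorption near the positive orthant

We use Hörmander's theorem [H] in the following form. On a bounded pseudoconvex open set in ℂⁿ, every $\bar\partial$-closed (0,1)-form α ∈ L² equals $\bar\partial u$ for some u with $\|u\|_2\le K\|\alpha\|_2$. The constant K depends only on n and an upper bound for the diameter.

**Lemma 9.** *There is d ∈ [1/C,1] such that the following holds with τ = cd²/20. Let Y be holomorphic on $\Omega_{1+2\tau}$. Suppose that |Y| ≤ 1 on $\Omega_{3/4}$, and that |Y| ≤ a ≤ 1 wherever $\operatorname{dist}(z,\mathbb R^n_+)\ge2d$. Then there is g, holomorphic on an open set containing $D\cup H(\Omega_{1+\tau})$, with*
$$\|g\|_D\le C,\qquad|g\circ H-Y|\le Ca\ \text{ on }\Omega_{1+\tau}.$$

*Proof.* Put $\Delta(z)=Q(z^+)-\rho(H(z))$. Since all the coefficients are nonnegative,
$$0\le\Delta(z)\le C\operatorname{dist}(z,\mathbb R^n_+).$$
Write Lev for the Levi form. On Ω₃, off the coordinate hyperplanes, we claim that
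$$|\partial\Delta|^2\le C_1\operatorname{Lev}(\rho\circ H),\qquad|\partial\Delta|^2\le C_1\Delta\operatorname{Lev}(Q(z^+)) \tag{5.1}$$
as Hermitian forms, with C₁ ≥ 1 controlled.

The first inequality holds because Δ is C-Lipschitz and $\operatorname{Lev}(\rho\circ H)(\xi)=c|DH\,\xi|^2$. For the second, use coordinates ζ with $z_i=\zeta_i^2$. There $Q(z^+)=\sum Q_m|\zeta^m|^2$ has Levi form at least c. Also Δ is nonnegative, with controlled second derivatives in ζ, on a 1/C-neighbourhood of the region considered. Taylor's formula then gives $|\nabla_\zeta\Delta|^2\le C\Delta$. This proves (5.1).

Put $b=1/(4C_1)$, $x_1=\frac14(b/4)^{1/b}$ and $x_0=2^{-1/b}x_1$. Note that 1/x₀ is controlled. Define β by β(0) = 0 and
$$\beta'(x)=\min\big(1,\max(0,(x_1/x)^b-bx)\big).$$
Then β(x) = x on [0,x₀], β is constant on [1/4,∞), and β(x) ≤ min(x,1/4). Where 0 < β′ < 1, we have
$$-\beta''=\frac{b\beta'}x+b(1+b)\le\frac{\beta'}{C_1x}+\frac{1-\beta'}{C_1}.$$
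By (5.1), the Levi form of ρ∘H + β(Δ), namely
$$(1-\beta')\operatorname{Lev}(\rho\circ H)+\beta'\operatorname{Lev}(Q(z^+))+\beta''|\partial\Delta|^2,$$
is nonnegative almost everywhere. This function is locally $C^{1,1}$ off the coordinate hyperplanes and continuous across them. It is therefore plurisubharmonic on Ω₃.

On the pseudoconvex set V = {c|w|² < 3, ρ < 2}, define
$$\tilde\rho=\rho+\beta(\Delta\circ H^{-1})\ \text{ on }H(\Omega_3),\qquad\tilde\rho=\rho+\beta(1/4)\ \text{ off }H(\overline\Omega_{9/4}).$$
The definitions agree on the overlap, where Δ > 1/4. So $\tilde\rho$ is plurisubharmonic, and $U=\{w\in V:\tilde\rho<1+2\tau\}$ is pseudoconvex.

We have $\tilde\rho\le\rho+1/4$. We also have $\tilde\rho(H(z))\le Q(z^+)$, with equality when Δ(z) ≤ x₀. Thus U contains $H(\Omega_{1+2\tau})$ and a 1/C-neighbourhood of $D\cup H(\Omega_{1+\tau})$. Moreover, the set $U\cap H(\{z\in\Omega_3:\Delta\le x_0\})$ is closed in U and contained in $H(\Omega_{1+2\tau})$.

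Choose d so that Δ ≥ x₀/2 implies $\operatorname{dist}(z,\mathbb R^n_+)\ge2d$. Take a cutoff χ₀ with values in [0,1] and controlled derivative, equal to 1 on [0,x₀/2] and to 0 on [x₀,∞). The function
$$Y_0=(\chi_0(\Delta)Y)\circ H^{-1},$$
extended by zero, is locally Lipschitz on U. It satisfies $|\bar\partial Y_0|\le Ca$. Also |Y₀| ≤ 1 on D, because 1/2 + x₀ < 3/4.

Solve $\bar\partial u=\bar\partial Y_0$ with $\|u\|_2\le Ca$. Interior estimates, using also $|\bar\partial u|\le Ca$, give |u| ≤ Ca on $D\cup H(\Omega_{1+\tau})$. Take g = Y₀ − u. ∎

### 5.2. A weight that decreases under the rotation

By (E), there is a controlled integer T with the following property. Whenever c|z|² ≤ 1, some $\Lambda^{-s}z$ with 1 ≤ s ≤ T lies within d/2 of $\mathbb R^n_+$. Indeed, for every integer K ≥ 1, the Erdős–Turán–Koksma inequality bounds the discrepancy of $(\lambda^{-s})_{1\le s\le T}$ by
$$O_n\Big(K^{-1}+T^{-1}\sum_{0<\|v\|_\infty\le K}|\lambda^v-1|^{-1}\Big).$$

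We use this to build an escape function, as in microlocal analysis. Put $\chi=\max(0,1-\operatorname{dist}(\cdot,\mathbb R^n_+)/d)$ and
$$\psi(z)=\frac{\tau d}{T^2}\sum_{s=0}^{T-1}(T-s)\chi(\Lambda^{-s}z),\qquad\tau'=\frac{\tau d}{2T^2}.$$
Then ψ is 1-Lipschitz and 0 ≤ ψ ≤ τ. Since
$$\psi(\Lambda^{-1}z)-\psi(z)=2\tau'\Big(\sum_{s=1}^T\chi(\Lambda^{-s}z)-T\chi(z)\Big),$$
we have
$$\psi(z)\le\psi(\Lambda^{-1}z)-\tau'\quad\text{if }c|z|^2\le1\text{ and }\operatorname{dist}(z,\mathbb R^n_+)\ge d. \tag{5.2}$$

The series $Q^0=Q-c\sum z_i^2$ has nonnegative coefficients. On $\ell^1=\ell^1(\mathbb N^n\setminus0)$ put
$$\pi y=(y_{e_i}/c)_i,\qquad\varphi(y)=\|y\|_1+c|\pi y|^2,\qquad(\Lambda y)_m=\lambda^my_m.$$
The point $y(z)=(Q^0_mz^m)_m$ satisfies πy(z) = z and $\varphi(y(z))=Q(z^+)$.

Each $p\in\ell^\infty$ defines a function p(z) = ⟨p,y(z)⟩, bounded by $3\|p\|_\infty$ on Ω₃. We write p∘Λ for $(\lambda^mp_m)_m$. Define the subadditive weight
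$$W(p)=\sup\{\operatorname{Re}\langle p,y\rangle:\ \varphi(y)+\psi(\pi y)\le1\}.$$
On the ball $\|y\|_1\le2$, the function φ + ψ∘π has a Lipschitz constant C₀ = C₀(n) ≥ 1. It follows that $\|p\|_\infty/(2C_0)\le W(p)\le\|p\|_\infty$. With κ = τ′/C₀, it also follows that
$$\varphi(y)+\psi(\pi y)\le1-\tau'\quad\Longrightarrow\quad\operatorname{Re}\langle p,y\rangle\le(1-\kappa)W(p), \tag{5.3}$$
because the ball of radius κ around such a y lies in the set defining W.

**Lemma 10.** *Each p satisfies at least one of the following.*

(a) $W(p\circ\Lambda)\le(1-\kappa)W(p)$.

(b) $\operatorname{Re}p(z)\le(1-\kappa)W(p)$ *for all* $z\in\Omega_{1+2\tau}$ *with* $\operatorname{dist}(z,\mathbb R^n_+)\ge2d$.

*Proof.* Suppose (a) fails. Then there is y with φ(y) + ψ(πy) ≤ 1 such that $y^*=\Lambda y$ satisfies $\operatorname{Re}\langle p,y^*\rangle>(1-\kappa)W(p)$. Since $\varphi(y^*)=\varphi(y)$, statements (5.2) and (5.3) force $\operatorname{dist}(\pi y^*,\mathbb R^n_+)<d$.

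Let z be as in (b), so that $|z-\pi y^*|\ge d$. By the parallelogram law, the midpoint $\bar y$ of $y^*$ and y(z) satisfies
$$\varphi(\bar y)+\psi(\pi\bar y)\le1+\tau-cd^2/4+\tau=1-3\tau.$$
Apply (5.3) to $\bar y$ and use $p(z)=2\langle p,\bar y\rangle-\langle p,y^*\rangle$. ∎

### 5.3. A Banach algebra

The *atoms* $e^{p-W(p)}$ are bounded by 1 on $\Omega_{3/4}$. Take their closed absolutely convex hull for the topology of coefficientwise convergence of Taylor series. This hull is compact. It is closed under products, because W is subadditive. Hence it is the unit ball of a Banach algebra 𝒜, whose norm dominates the supremum norm on $\Omega_{3/4}$.

Applying Cauchy's formula to $s\mapsto e^{sz_i}$ gives $\|z_i\|_{\mathcal A}\le e^{1/c}$.

**Lemma 11.** *If Y is holomorphic and bounded by 1 on $\Omega_{1+\tau}$, then $\|Y\|_{\mathcal A}\le C$. Its Taylor tail beyond degree K has norm at most $Ce^{-K/C}$.*

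*Proof.* Since $\Omega_{1+\tau}\supset(1+1/C)\overline\Omega_1$, Cauchy's inequalities reduce the lemma to the bound
$$\|z^k\|_{\mathcal A}\le(C|k|)^{C\sqrt{|k|}}\sup_{\Omega_1}|z^k|\qquad(k\ne0). \tag{5.4}$$

Let $x\in\mathbb R^n_+$ maximize $x^k$ subject to Q(x) ≤ 1. Then Q(x) = 1 and $k_i=\nu x_i\partial_iQ(x)$ for all i, where 0 < ν ≤ |k|. In particular $x_i\ge1/(C|k|)$ if $k_i>0$. Define p by
$$\langle p,y\rangle=\nu\Big(\sum_my_m+2c\,x\cdot\pi y\Big).$$
If φ(y) ≤ 1, then $|\langle p,y\rangle|\le\nu(1+c|x|^2)=p(x)$. Therefore $\|e^{p(\theta z)}\|_{\mathcal A}\le e^{p(x)}$ for every diagonal unitary θ.

Let $\mu_m=p_mQ^0_mx^m$. Then $\sum\mu_m=p(x)$ and $\sum\mu_mm=k$. Lemma 7 gives $\mu_m\le C|k|e^{-|m|/C}$, so $\sum|m|\sqrt{\mu_m}\le C\sqrt{|k|}$. Thus $k'=\sum\lfloor\mu_m\rfloor m$ satisfies k′ ≤ k coordinatewise, and $|k-k'|\le C\sqrt{|k|}$.

For μ ≥ 0 we have $\mu^{\lfloor\mu\rfloor}/\lfloor\mu\rfloor!\ge e^{\mu-2\sqrt\mu}$. This is clear for μ < 1. For μ ≥ 1, Chebyshev's inequality shows that the mode of the Poisson law has probability at least $3/(20\sqrt\mu)\ge e^{-2\sqrt\mu}$. Hence
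$$[e^p]_{k'}\,x^{k'}\ge\prod_m\frac{\mu_m^{\lfloor\mu_m\rfloor}}{\lfloor\mu_m\rfloor!}\ge e^{p(x)-C\sqrt{|k|}}.$$
Averaging $\theta^{-k'}e^{p(\theta z)}$ over θ gives $\|z^{k'}\|_{\mathcal A}\le e^{C\sqrt{|k|}}x^{k'}$. Finally,
$$\|z^{k-k'}\|_{\mathcal A}\le(C|k|)^{|k-k'|}x^{k-k'}.$$
Multiplying the two bounds proves (5.4). ∎

Lemma 11 and Cauchy's inequalities give the following fact.

(∗) *If $\sum\Theta_\alpha(z)\xi^\alpha$ is holomorphic and bounded by 1 on Ω₂ × {|ξ| < 1/C}, then $\|\Theta_\alpha\|_{\mathcal A}\le C'^{\,1+|\alpha|}$ with C′ controlled.*

### 5.4. The linear equation

For a small ϱ > 0, define spaces 𝒱 and 𝒢 by the norms
$$\|v\|_{\mathcal V}=\|v\|_{\mathcal A}+\sum_{\alpha\in\mathbb N^n}\frac{\varrho^{|\alpha|}}{\alpha!}\|(\partial^\alpha v)\circ\Lambda\|_{\mathcal A},\qquad\|g\|_{\mathcal G}=\|g\|_D+\|g\circ H\|_{\mathcal A}.$$
Their closed balls are compact for coefficientwise convergence, so both spaces are complete.

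The sum over α is the norm of v(Λz+ξ) in the Banach algebra of power series in ξ over 𝒜, with weights $\varrho^{|\alpha|}$. By (∗), we can fix ϱ ≥ 1/C so that, for every p, the series p(Λz+ξ) − p(Λz) has norm at most κW(p) in this algebra. Exponentiating gives
$$\|e^{p-W(p)}\|_{\mathcal V}\le2\quad\text{in case (a) of Lemma 10}. \tag{5.5}$$

For vector-valued functions, add the norms of the components. Consider the bounded operator
$$L:\mathcal V^n\times\mathcal G^n\to\mathcal A^n,\qquad L(v,g)=v\circ\Lambda-\Lambda v+DH(\Lambda z)^{-1}\,g\circ H.$$

**Lemma 12.** *Every Y = O(2) in 𝒜ⁿ equals L(v,g) for some v, g = O(2) with $\|v\|_{\mathcal V}+\|g\|_{\mathcal G}\le C\|Y\|_{\mathcal A}$.*

*Proof.* Fix ε₀ ∈ (0,1) with 1/ε₀ controlled, and ignore the conditions at 0 for now. We claim that each Y in the unit ball has a decomposition
$$Y=L(v,g)+Y'+Y'',\qquad\|Y'\|_{\mathcal A}\le\epsilon_0,\qquad\|v\|_{\mathcal V}+\|g\|_{\mathcal G}+\sup_{\Omega_2}|Y''|\le C.$$
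The set of Y with such a decomposition is absolutely convex, and it is coefficientwise closed by compactness. So it suffices to treat $Y=e^{p-W(p)}e_j$. Let K be a large controlled number.

- If W(p) ≤ K, take Y″ = Y.
- If W(p) > K and (a) holds, take $v=-\Lambda^{-1}Y$ and Y′ = −v∘Λ. Then $\|Y'\|_{\mathcal A}\le e^{-\kappa K}$, and (5.5) bounds v.
- If W(p) > K and (b) holds, apply Lemma 9 to the components of DH(Λz)Y, after division by a controlled constant. We obtain g with $\|g\|_D\le C$ such that Y′ = Y − L(0,g) is bounded by $Ce^{-\kappa K}$ on $\Omega_{1+\tau}$. Lemma 11 gives $\|Y'\|_{\mathcal A}\le Ce^{-\kappa K}$. It also bounds g∘H = DH(Λz)(Y − Y′) in 𝒜.

The constants in the last two cases do not depend on K. A suitable K therefore proves the claim.

Now let Y = O(2). Remove the affine parts of v, g and Y′, and put their contributions into Y″. This multiplies the bound on Y′ by a controlled factor independent of ε₀. Choose ε₀ so that the new Y′ has norm at most 1/4. All the terms are now O(2), and Y″ still has a controlled bound on Ω₂.

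By Lemma 11, Y″ is a polynomial of controlled degree plus a tail of norm at most 1/4. This polynomial equals $L(\tilde v,0)$, where $\tilde v_{k,j}=Y''_{k,j}/(\lambda^k-\lambda_j)$. By (E), $\|\tilde v\|_{\mathcal V}$ is controlled.

We have solved the equation up to an O(2) error of norm at most 1/2. Iterate and sum the geometric series. ∎

### 5.5. Proof of Theorem 8

The map
$$\Theta(z,\xi)=H^{-1}(H(\Lambda z)+\xi)-\Lambda z=DH(\Lambda z)^{-1}\xi+O(|\xi|^2)$$
is holomorphic and bounded by C on Ω₂ × {|ξ| < 1/C}. Put γ = Θ(z, g∘H), so that $H^{-1}\circ(N+g)\circ H=\Lambda+\gamma$. The required identity is
$$(\mathrm{id}+v)\circ(\Lambda+\gamma)=(\Lambda+f)\circ(\mathrm{id}+v).$$
It reads $L(v,g)+\mathcal N(v,g)=f$, where
$$\mathcal N(v,g)=\big[\gamma-DH(\Lambda z)^{-1}g\circ H\big]+\big[v(\Lambda z+\gamma)-v(\Lambda z)\big]-\big[f(z+v)-f(z)\big].$$

Work in the subspace of O(2) elements of 𝒱ⁿ × 𝒢ⁿ, on a ball of radius a ≤ 1/C. By (∗) and the definition of 𝒱, each bracket is a power series converging in 𝒜ⁿ, and it is O(2). The first two brackets are at least quadratic in (v,g). The third has no constant term in v, and its coefficients carry a factor ε. So $\mathcal N(0)=0$, and $\mathcal N$ is C(a+ε)-Lipschitz on this ball. Also $\|f\|_{\mathcal A}\le C\epsilon$.

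Start from (0,0), and repeatedly add the preimage of the residual $f-L(v,g)-\mathcal N(v,g)$ given by Lemma 12. Take a = C′ε with C′ controlled and large enough, and then require ε ≤ 1/C for a larger controlled C. The iterates stay in the ball, and the residual is at least halved at each step. The limit is the required solution. ∎

## 6. Proof of Proposition 6

Let f = O(2) satisfy $\sup_{\Omega_3}|f|\le e^{-t}/C$, with C from Theorem 8. Write N + g = Λ + f₁. By (4.2), $\|f_1\|_D\le2e^{-2t/3}$. Since D is (1/t,r)-good, (2.1) gives
$$|h_{f_1}-\mathrm{id}|\le2te^{-2t/3}\quad\text{on }\mathbb D_r.$$
By uniqueness of the formal linearization,
$$h_f=(\mathrm{id}+v)\circ H^{-1}\circ h_{f_1}.$$
The maps id + v, H and $h_{f_1}$ are all within $e^{-t/6}$ of the identity on $\mathbb D_r$. So $h_f$ converges on $\mathbb D_{r-1/t}$, with $|h_f-\mathrm{id}|\le1$.

Finally, let $\tilde f=O(2)$ satisfy $\|\tilde f\|_{D'}\le e^{-t}/(2C)$. By Lemma 7, the preceding argument applies to $f(z)=\vartheta\tilde f(z/\vartheta)$. We have $h_{\tilde f}(z)=h_f(\vartheta z)/\vartheta$ and $(r-1/t)/\vartheta\ge r-t^{-1/2}$. Also $\mathbb D_r\subset D'$ by (4.1).

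This proves Proposition 6, and with it Theorem A. ∎

## 7. Proof of Theorem B

**Construction.** Let $(x_i)$ be a sequence in [1/3,2/3]. Choose primes $q_i$ with q₁ large and $e^{2q_i}\le q_{i+1}\le2e^{2q_i}$. Put
$$T_i=q_i/i,\qquad a_i=\lfloor x_iq_i\rfloor,\qquad b_i=q_i-a_i,\qquad l_i=(a_i,b_i).$$
Each $l_i$ is primitive. Choose real numbers $y_i$ with
$$a_i\sqrt2+b_iy_i\in\mathbb Z,\qquad|y_{i+1}-y_i-e^{-T_i}/b_i|\le1/b_{i+1}.$$
Their limit y satisfies $b_i(y-y_i)=e^{-T_i}(1+o(1))$. Let (λ₁,λ₂) have arguments (2π√2, 2πy).

Let v = (a,b) ∈ ℤ² be large, and let i be least with $|v|\le e^{T_i/3}$. If $v=ml_i$ for an integer m, then
$$-\log|\lambda^v-1|=T_i-\log|m|+O(1). \tag{7.1}$$
Otherwise $ab_i-ba_i\ne0$, and $b_i(a\sqrt2+by_i)\equiv(ab_i-ba_i)\sqrt2\pmod1$. Since $\operatorname{dist}(s\sqrt2,\mathbb Z)\ge1/(3|s|)$ for nonzero integers s, we get
$$\operatorname{dist}(a\sqrt2+by_i,\mathbb Z)\ge\frac1{3q_i^2|v|}.$$
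The error $|b(y-y_i)|\le e^{-2T_i/3}$ is negligible in comparison. By minimality of i, $\log q_i\le3T_{i-1}^2=O(\log^2|v|)$. Hence
$$-\log|\lambda^v-1|=O(\log^2|v|). \tag{7.2}$$

If n > 2, use Borel–Cantelli to choose λ₃,…,λₙ so that $|\lambda^v-1|\ge\mathrm{const}\,|v|^{-n-1}$ whenever (v₃,…,vₙ) ≠ 0. Then every large v ∈ ℤⁿ satisfies (7.1) or (7.2).

It follows that there are no exact relations and that (E) holds. Moreover,
$$\log(1/\omega(m))=T_i+O(\log^2m)\qquad(q_i<m\le q_{i+1}).$$
This estimate holds for every choice of $(x_i)$. Since $\sum T_i/q_i=\infty$, condition (B) fails.

**A fixed direction.** Define λ′ by taking $x_i=1/2$. Then $k^i=l_i+e_1=N_i(e_1+e_2)$, where $N_i=(q_i+1)/2$. We have
$$\delta_{k^i}\ge\varepsilon_{k^i}^{-1}\,\delta_{k^{i-1}}^{\lfloor N_i/N_{i-1}\rfloor}.$$
So $g_i=N_i^{-1}\log\delta_{k^i}$ satisfies $g_i\ge1/i+(1-N_{i-1}/N_i)g_{i-1}$ for large i. Since $\sum N_{i-1}/N_i<\infty$, we get $g_i\to\infty$. Thus (S) fails, and by Theorem A a generic germ is not linearizable.

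**Rotating directions.** Define λ by taking $x_i=(1+\{i\sqrt2\})/3$, where braces denote the fractional part. Then
$$|x_i-x_{i'}|\ge\frac1{9|i-i'|}\qquad(i\ne i').$$
By (7.1) and (7.2), every large active level t lies in some interval $[T_i/3,2T_i]$. For such t, every t-resonant k has the form $ml_i$ or $ml_i+e_j$ with m ≥ 1. Hence
$$|k|\ge q_i,\qquad k_1/|k|=x_i+O(1/q_i).$$
Each of these intervals contains at most three levels. By Lemma 3, it suffices to prove $\Gamma_{\mathcal T}(k)=O(|k|)$ when 𝒯 consists of one level $t_i\in[T_i/3,2T_i]$ for each large i.

Fix nested partitions of X, and choose a point of X uniformly at random. Let $B_i$ be its cell at level $t_i$, and let $Z_i$ be the proportion of colour 1 in $B_i$. Only finitely many levels can have counted cells. As i decreases, $(Z_i)$ is a martingale with values in [0,1].

Call i a *visit* if $B_i$ is counted. The total gain is
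$$\#X\cdot\mathbb E\sum_{\text{visits }i}\frac{t_i}{\#B_i}\ \le\ 2\,\#X\cdot\mathbb E\sum_{\text{visits }i}\frac1i .$$
Let i > i′ be consecutive visits. If $i-i'\le\sqrt i$, then $|Z_i-Z_{i'}|\ge1/(10\sqrt i)$. Otherwise $i'^{-1/2}-i^{-1/2}\ge1/(2i)$. In both cases,
$$\frac1i\le100\,(Z_i-Z_{i'})^2+2\big(i'^{-1/2}-i^{-1/2}\big).$$
Successive visits are stopping times. By orthogonality of martingale increments, the expected sum of the squares is at most 1. The second term telescopes, and the last visit contributes at most 1.

The total gain is therefore O(#X). So (S) holds, and every germ with linear part Λ is linearizable. ∎
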